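\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Af}{\mathbb A_f}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Th}{\operatorname{Th}}
\newcommand{\Mp}{Mp(2,\Af)}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{On the modularity of Darmon points\\ over totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By a theorem of Gross, Kohnen, and Zagier, the Heegner points on an elliptic
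curve over $\Q$ coming from different imaginary quadratic fields are multiples
of a single point, and the multipliers are the Fourier coefficients of a modular
form of weight $3/2$. We prove the same statement for archimedean Darmon points
over a totally real field, including the ATR points of Darmon and Logan. These
points are defined by integration over non-algebraic chains, and are not known
to be algebraic.

This settles a conjecture of G\"artner, without assuming the algebraicity or the
period relations that were used to formulate it. It follows that the traces of
the Darmon points attached to a given elliptic curve and quaternion algebra
generate a group of rank at most one, and that the trace is torsion whenever the
corresponding twisted $L$-value vanishes.
\end{abstract}

\section{Introduction}\label{sec:intro}

Let $E$ be an elliptic curve over $\Q$. Complex multiplication attaches to each
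suitable field $\Q(\sqrt{-m})$ a Heegner point, whose trace $P_m$ lies in
$E(\Q)$. Gross, Kohnen, and Zagier \cite{GKZ} showed that modulo torsion
\begin{equation}\label{classical}
 P_m \ = \ c(m)\,P_E\,,
\end{equation}
where $P_E$ does not depend on $m$ and the $c(m)$ are Fourier coefficients of a
cusp form of weight $3/2$. Borcherds \cite{Borcherds} found a second proof, and
Yuan, Zhang, and Zhang \cite{YZZ} extended the theorem to CM points on Shimura
curves over a totally real field $F$.

For a quadratic extension $K/F$ which is not CM there are no Heegner points.
Darmon \cite[Ch.~8]{Darmon} and Darmon--Logan \cite{DL} proposed a substitute
when $K$ is almost totally real (ATR), meaning that it has exactly one complex
place. G\"artner \cite{Gartner} extended their construction to all $K$ having
both real and complex places. If $r-1$ real places of $F$ split in $K$, then $K$
determines real tori of dimension $r-1$ inside a quaternionic Shimura variety
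$X$ of complex dimension $r$. For example, when $F$ is real quadratic these are
closed geodesics on a surface such as the Hilbert modular surface. One integrates
a harmonic $r$-form attached to $E/F$ over a chain bounding such a cycle, and
obtains a point of a complex torus $\C/\cL$. The period conjectures of Oda and
Yoshida \cite{Oda,Yoshida} predict that $\C/\cL$ is isogenous to $E(\C)$.
Darmon's conjecture predicts that the resulting {\em Darmon points} are defined
over class fields of $K$, with an explicit reciprocity law. The evidence for this
is mainly numerical \cite{DL,GM}.

Assuming these conjectures, and that $E(F)$ has rank one, the trace to $F$ of a
Darmon point is an integer multiple of a generator modulo torsion. G\"artner
\cite{Gartner} conjectured that as $K$ varies these integers are proportional to
Fourier coefficients of a Hilbert modular form of weight $3/2$. We prove this
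conjecture here. Our results are unconditional: the reciprocity law says which
sum of cycles ought to give the trace, and we work directly with that sum.

To state them, fix the quaternion algebra $B$ defining $X$; we allow $B=M_2(F)$.
The relevant fields are $K_m=F(\sqrt{-\delta m})$, where $\delta$ is fixed and
$m\in F$ is totally positive (written $m\gg0$). As in \cite{Kudla,YZZ}, the
cycles attached to $K_m$ are assembled into weighted sums $Z(m,\phi)$, where
$\phi$ is a rational-valued Schwartz function that imposes congruence
conditions. For a cuspidal harmonic $r$-form $\omega$ with rational periods we
consider
\begin{equation}\label{introP}
 P(m,\phi,\omega) \ = \ \int_\Delta\omega \ \in \ \R/\Q\,,
 \qquad \partial\Delta=Z(m,\phi)\,.
\end{equation}
Section~\ref{sec:cycles} gives the precise definition, which includes a volume
factor and does not require $Z(m,\phi)$ to bound. The traces of the Darmon points
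in $(\C/\cL)\otimes\Q$ are the numbers (\ref{introP}) multiplied by a fixed period
(Remark~\ref{rem:darmon}).

\begin{thm}\label{thm:modular}
For all $\phi$ and $\omega$ as above there is a holomorphic Hilbert cusp form
$\sum_{m\gg0}a(m)q^m$ of parallel weight $3/2$, with real coefficients, such that
\[
 P(m,\phi,\omega) \ \equiv \ a(m) \pmod{\Q} \qquad\text{for all } m\gg0\,.
\]
\end{thm}

For a Hecke eigenform we obtain the exact analog of (\ref{classical}).

\begin{thm}\label{thm:main}
Let $\pi$ be an automorphic representation of $B^\times/F^\times$ corresponding
to a Hilbert newform of parallel weight two with rational Hecke eigenvalues.
There is an element $P_\pi\in\R/\Q$ with the following property. For every
$\phi$, and every $\pi$-isotypic $\omega$ with rational periods, there is a
Hilbert cusp form $\sum_{m\gg0}c_{\phi,\omega}(m)q^m$ of parallel weight $3/2$
with rational coefficients such that
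\[
 P(m,\phi,\omega) \ = \ c_{\phi,\omega}(m)\,P_\pi
 \qquad\text{for all } m\gg0\,.
\]
Those of these cusp forms which are nonzero lie in a single irreducible
representation, which corresponds to $\pi$ under the Shimura--Waldspurger
correspondence at every finite place.
\end{thm}

Under G\"artner's hypotheses the integers in his conjecture are therefore a fixed
rational multiple of the $c_{\phi,\omega}(m)$. This is his conjecture, with the
cycles weighted as in the CM case \cite{YZZ}. Without those hypotheses we still
obtain two properties that algebraic points would be expected to have.

\begin{cor}\label{cor:rank}
Let $E/F$ be a modular elliptic curve whose automorphic representation transfers
to $B$.

1) The traces of the Darmon points on $E$ attached to all the fields
$K_m\subset B$ span a $\Q$-subspace of $(\C/\cL)\otimes\Q$ of dimension at most
one.

2) If the $L$-function of the twist of $E$ by $K_m/F$ vanishes at its center,
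then the traces attached to $K_m$ are torsion.
\end{cor}

In particular, if a single non-torsion trace comes from $E(F)\otimes\Q$, then all
of them do. We do not prove that any Darmon point is algebraic.

More is known about Darmon's $p$-adic construction over real quadratic fields.
There Bertolini and Darmon \cite{BD} proved rationality results for genus
characters, and theorems of Gross--Kohnen--Zagier type are due to
Darmon--Tornar\'\i a \cite{DT} and Darmon--Vonk \cite{DV}. Those arguments are
$p$-adic. To our knowledge no general relation between archimedean Darmon points
for different fields $K$ has been proved before. G\"artner related his cycles to
Kudla's with a view to adapting \cite{YZZ}. The difficulty is that the proofs of
(\ref{classical}) use heights, meromorphic functions, or Picard groups, and none
of these is available for real tori. The theorem of Kudla and Millson \cite{KM2}
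does apply to such cycles, but it concerns only their homology classes.

Our proof maps $X$ into a larger locally symmetric space $\wt X$, which is not
Hermitian and has real rank $r+1$. The $r$-cycle dual to $\omega$ becomes a
boundary in $\wt X$. We integrate the Kudla--Millson theta series of $\wt X$ over
a current whose boundary is the form $\omega$ itself. The result is modular by
construction, and it is holomorphic because of the Hodge type of $\omega$ in the
one variable where $K$ imposes a complex structure. Its Fourier coefficients are
combinations of the numbers (\ref{introP}), plus rational intersection numbers
which disappear in $\R/\Q$. The device of enlarging a quadratic space to kill
cohomology, and then dividing by a theta function, is taken from
\cite{Borcherds,YZZ,Kudla2}. Integrals of Kudla--Millson forms over chains with
boundary have been used to study linking numbers by Funke--Millson \cite{FM} and
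Christensen \cite{Chr1,Chr2}, who obtain non-holomorphic modular forms.

Section~\ref{sec:cycles} defines the cycles and their periods.
Section~\ref{sec:theta} recalls the theta series, and Section~\ref{sec:estimates}
proves three lemmas about Fourier coefficients. Theorems~\ref{thm:modular} and
\ref{thm:main} are proved in Sections~\ref{sec:proof1} and \ref{sec:proof2}.
Section~\ref{sec:questions} discusses some questions that remain.

\section{Special cycles on quaternionic Shimura varieties}\label{sec:cycles}

Number the real places of $F$, write $a_j$ for the $j$-th conjugate of $a\in F$,
and let $\Af$ be the ring of finite adeles of $F$. Fix $2\le r\le[F:\Q]$ and a
quaternion algebra $B/F$ whose split real places are $1,\dots,r$. Choose
$\delta\in F^\times$ with $\delta_j<0$ exactly when $2\le j\le r$. Let $V$ be the
space of trace zero elements of $B$, with the quadratic form
$Q(x)=\frac12(x,x)=\delta\operatorname{Nrd}(x)$. Its signature is $(1,2)$ at the
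first place, $(2,1)$ at the places $2,\dots,r$, and $(3,0)$ at the others. Put
$G=SO(V)=B^\times/F^\times$.

For $j\le r$ let $D_j$ be the space of oriented maximal negative definite
subspaces of the $j$-th completion of $V$. It is equivariantly isomorphic to
$\C\smallsetminus\R$, and the involution $\iota_j$ which reverses the orientation
of the subspace corresponds to complex conjugation. Put $D=D_1\times\dots\times D_r$
and
\[
 X \ = \ X_U \ = \ G(F)\backslash D\times G(\Af)/U\,.
\]
We only use compact open subgroups $U$ which preserve a lattice $L\subset V$ and
act trivially on $L/3L$. These are cofinal, and $X_U$ is then a complex manifold
of dimension $r$. It is compact unless $B=M_2(F)$.

A differential form on $X$ has {\em moderate growth} if it and its exterior
derivative have pointwise norm $O(e^{C\varrho})$ for some $C$, where $\varrho$ is
the distance to a base point in each component. It is {\em rapidly decreasing} if
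this holds for every negative $C$. If $\alpha$ has moderate growth and $\beta$ is
rapidly decreasing, then $\int_Xd(\alpha\wedge\beta)=0$, since $X$ is complete.

\subsection*{Harmonic forms}

Let $\cH(U)$ be the span of the holomorphic cuspidal $r$-forms on $X_U$ and their
pullbacks under the group $I=\langle\iota_1,\dots,\iota_r\rangle$. These forms are
closed and rapidly decreasing, and they have degree one in each factor $D_j$. Let
$\cH_\Q(U)$ consist of those with rational periods, and let $\cH$ and $\cH_\Q$
be the unions over $U$. We call a form {\em locally invariant} if its lift to each
component of the symmetric space is invariant under the identity component of the
real group. We use the following facts from \cite{MS} and, in the noncompact
case, from \cite{Harder} and \cite[\S5]{Borel}.
\begin{enumerate}
\item[(H1)] $H^{r-1}(X,\C)$ is spanned by locally invariant forms.
\item[(H2)] $\cH(U)=\cH_\Q(U)\otimes\C$. Each $\omega\in\cH_\Q(U)$ can be written
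$\omega=\omega_c+d\beta$ with real forms $\omega_c$ and $\beta$, where $\beta$ is
rapidly decreasing and $\omega_c$ represents a class in $H^r_c(X,\Q)$.
\item[(H3)] As a representation of $G(\Af)\times I$, the space $\cH$ is
$\bigoplus_\pi\pi_f\otimes\C[I]$. Here $\pi$ runs over the automorphic
representations of $G$ corresponding to Hilbert newforms of parallel weight two.
\end{enumerate}

\subsection*{Cycles}

Let $\xi=\xi_1\oplus\dots\oplus\xi_r$ be the tautological bundle on $D$. It is
oriented, has rank $r+1$, and carries the metric $|y|^2=-(y,y)$. Orthogonal
projection turns $x\in V$ into a section $s_x=(s_{x,1},\dots,s_{x,r})$ of $\xi$.
For $x\ne0$ this section is transverse to zero, and its zero set $D_x$ is empty
unless $Q(x)\gg0$. We orient $D_x$ so that $\xi\oplus TD_x$ has the complex
orientation of $D$.

Suppose $Q(x)=m\gg0$. Then $F(x)\cong K_m$, the stabilizer of $x$ is the
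anisotropic torus $T=K_m^\times/F^\times$, and each component of $D_x$ is the
product of a point of $D_1$ and $r-1$ geodesics. Let $S(V)$ be the space of
Schwartz--Bruhat functions on $V\otimes\Af$, and $S_\Q(V)$ its subspace of
rational-valued functions. For $\phi\in S_\Q(V)^U$ the cycle
\[
 \sum_{g\in G(\Af)/U}\ \sum_{x\in V,\ Q(x)=m}\phi(g^{-1}x)\;D_x\times\{g\}
\]
is $G(F)$-invariant, and we let $Z(m,\phi)$ be the cycle it defines on $X$. The
pairs $(x,g)$ which contribute form finitely many $G(F)$-orbits, so $Z(m,\phi)$ is
a compact rational $(r-1)$-cycle. This construction commutes with the action of
$G(\Af)$. Each $\iota_j$ reverses the orientations of both $D$ and $\xi$, and
hence fixes $Z(m,\phi)$. We put $Z(m,\phi)=0$ if $m$ is not totally positive.

\subsection*{Periods}

Choose a prime $\mathfrak p$ at which $B$ is split and $U$ has
$PGL(2,\mathcal O_{\mathfrak p})$ as a direct factor. Let $T_{\mathfrak p}$ be the
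usual Hecke operator, which is its own transpose, and put
\begin{equation}\label{udef}
 u \ = \ T_{\mathfrak p}^2-(N\mathfrak p+1)^2\,.
\end{equation}
The eigenvalues of $T_{\mathfrak p}$ on cusp forms have absolute value less than
$N\mathfrak p+1$, so $u$ is invertible on $\cH_\Q(U)$. By strong approximation,
$T_{\mathfrak p}$ acts on locally invariant forms as $N\mathfrak p+1$ times an
involution, so (H1) shows that $u$ kills $H_{r-1}(X,\Q)$. Consequently, for all
$\phi\in S_\Q(V)^U$,
\begin{equation}\label{uprops}
 (u\phi)(0)=0 \qquad\text{and}\qquad Z(m,u\phi)\ \text{is a boundary}.
\end{equation}
Fix a Haar measure on $G(\Af)$ giving compact open subgroups rational volume. For
$\omega\in\cH_\Q(U)$ define
\begin{equation}\label{Pdef}
 P(m,\phi,\omega) \ = \ \vol(U)\int_\Delta u^{-1}\omega \ \in \ \R/\Q\,,
 \qquad \partial\Delta=Z(m,u\phi)\,,
\end{equation}
where $\Delta$ is a finite smooth chain with rational coefficients. This is
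independent of $\Delta$ and $U$, and it is independent of $\mathfrak p$ because
Hecke operators at different primes commute. If $Z(m,\phi)=\partial\Delta_0$ we may
take $\Delta=u\Delta_0$, and then (\ref{Pdef}) equals $\vol(U)\int_{\Delta_0}\omega$.
The pairing is $\Q$-bilinear, and
\begin{equation}\label{Pinv}
 P(m,g\phi,g\omega) \ = \ P(m,\phi,\iota_j^*\omega) \ = \ P(m,\phi,\omega)
 \qquad\text{for } g\in G(\Af)\,.
\end{equation}

\begin{rem}\label{rem:darmon}
The $U$-orbit of $g^{-1}x$ is compact and open in the quadric $Q=m$, so we can
choose $\phi$ whose restriction to the quadric is the characteristic function of
this orbit. Then $Z(m,\phi)$ is the image of $D_x\times T(\Af)gU$. This is the sum
of the cycles of \cite{DL,Gartner} over a class group of $K_m$, together with their
images under $\iota_1$. It is the sum which the reciprocity law identifies with the
trace to $F$, and it is what we mean by ``trace''. Every $Z(m,\phi)$ is a rational
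combination of such sums.

The form integrated in \cite{DL,Gartner} to obtain this trace is
$\prod_{j=2}^r(1+\iota_j^*)\omega_E$, where $\omega_E$ is the holomorphic form
attached to $E$. By (H2) and (H3) it equals $\Omega_1\omega_1+\Omega_2\omega_2$,
where $\omega_1,\omega_2\in\cH_\Q$ are respectively even and odd under $\iota_1$,
and $\cL\otimes\Q=\Q\Omega_1+\Q\Omega_2$. By (\ref{Pinv}) the form $\omega_2$
contributes nothing, so the point of $(\C/\cL)\otimes\Q$ attached to $Z(m,\phi)$ is
$\vol(U)^{-1}\Omega_1P(m,\phi,\omega_1)$.
\end{rem}

\section{Kudla--Millson forms and theta series}\label{sec:theta}

Let $\tau=(\tau_j)$ lie in the product of $[F:\Q]$ upper half planes, put
$v=\operatorname{Im}\tau$, and write $q^n=\exp(2\pi i\sum n_j\tau_j)$ for $n\in F$.
Let $M_k$ be the space of holomorphic functions that are modular of parallel
weight $k\in\frac12\Z$ for some congruence subgroup. Since $F\neq\Q$, the
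G\"otzky--Koecher principle \cite{Gotzky} shows that no growth condition is needed,
and that only exponents $n=0$ and $n\gg0$ occur in their Fourier expansions. The
space $M_k$ is an admissible representation of the metaplectic group $\Mp$, and
multiplication of forms is equivariant. For integral $k$ the action factors through
$SL(2,\Af)$. The group $\Mp$ also acts on the Schwartz--Bruhat functions on any
quadratic space by the Weil representation, for the standard additive character
$\psi$. This action commutes with the orthogonal group. From now on
{\em equivariant} refers to $\Mp$.

Let $\Lambda=F^5$ with the sum of squares as quadratic form. The map
\[
 \theta:S(\Lambda)\to M_{5/2}\,,\qquad
 \theta(\phi')=\sum_{\lambda\in\Lambda}\phi'(\lambda)\,q^{Q(\lambda)}
\]
is equivariant. Put $W=V\oplus\Lambda$ and $\wt G=SO(W)$, and define $\wt D$,
$\wt X=\wt X_{\wt U}$, $\xi$, and $s_x$ for $W$ just as for $V$. If $U\subset\wt U$
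there is a natural map $X\to\wt X$, along which we pull back forms without
comment. For $x=(y,\lambda)\in W$ the restriction of $s_x$ to $D$ is $s_y$.

The noncompact factors of the real group of $\wt G$ are $SO(6,2)$ and $r-1$ copies
of $SO(7,1)$, so its real rank is $r+1$. Its arithmetic subgroups are irreducible
lattices. For an irreducible lattice in a connected semisimple Lie group with
finite center and no compact factors, every complex cohomology class of degree
less than the real rank is represented by an invariant form
(\cite[\S1]{BS}; see also \cite[Theorem~1.8]{LS} for congruence subgroups). Therefore
\begin{equation}\label{vanishing}
 H^r(\wt X,\C)\ \text{is spanned by locally invariant forms.}
\end{equation}

Let $\Th_j$ be the Thom form of Mathai and Quillen \cite{MQ} on the total space of
$\xi_j$, for the invariant connection $\nabla$. It is closed and invariant, has
fiber integral one, and equals $e^{-2\pi|y|^2}$ times a polynomial in $\nabla y$ and
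the curvature. Let $\Th_j'$ be its contraction with the radial vector field. For
$x\in W\otimes_\Q\R$ put
\[
 \kappa_j(x)=s_{x,j}^*\Th_j\,,\qquad \nu_j(x)=s_{x,j}^*\Th_j'\,,\qquad
 \kappa(x)=\kappa_1(x)\wedge\dots\wedge\kappa_r(x)\,.
\]
The forms $\kappa_j$ and $\nu_j$ come from the $j$-th factor of $\wt D$. The form
$\kappa_j$ is closed, of degree $2$ for $j=1$ and degree $1$ otherwise. Cartan's
formula gives
\begin{equation}\label{transgression}
 t\,\frac{d}{dt}\kappa_j(tx) \ = \ d\nu_j(tx)\,.
\end{equation}

On $D_1$ there is a constant $C_0$ such that
\begin{equation}\label{dc}
 \nu_1(x) \ = \ C_0\,(\partial-\bar\partial)\,e^{-2\pi|s_{x,1}|^2}\,.
\end{equation}
Indeed, write $s=s_{x,1}$ and let $J$ be rotation by a right angle in the plane
$\xi_1$. Then $\nu_1(x)=2e^{-2\pi|s|^2}\langle Js,\nabla s\rangle$. A tangent vector
at $z\in D_1$ is a linear map $A:z^\perp\to z$, the complex structure is
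$A\mapsto\pm JA$, and $\nabla_As=\pm A(x-s)$ for $x\in V\otimes\R$. Hence
$\nabla_{JA}s=J\nabla_As$, and so
$\langle Js,\nabla_As\rangle=-\frac12\,d|s|^2(JA)$. This is (\ref{dc}).

For $\Phi\in S(W)^{\wt U}$ define a closed $(r+1)$-form on $\wt X$ by
\begin{equation}\label{Thetadef}
 \Theta(\tau,\Phi)=\sum_{n\in F}\Theta_n(v,\Phi)\,q^n,\qquad
 \Theta_n(v,\Phi)=\sum_{x\in W,\ Q(x)=n}\Phi(g^{-1}x)\,\kappa(\sqrt v\,x)\,,
\end{equation}
where $g\in\wt G(\Af)$ is the adelic coordinate. By Branchereau's theorem
\cite{Branchereau}, $e^{-\pi(x,x)}\kappa_j(x)$ is a constant multiple of the
Schwartz form of Kudla and Millson for the $j$-th completion of $W$. That form has
weight $\frac12\dim W=4$ under the Weil representation \cite{KM1,KM2}. Hence
$\Theta(\tau,\Phi)$ transforms in $\tau$ like a Hilbert modular form of parallel
weight $4$, and $\Phi\mapsto\Theta(\cdot,\Phi)$ is equivariant. It is not
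holomorphic in $\tau$.

The majorant of $W\otimes_\Q\R$ at $z\in\wt D$ is the positive definite form
\begin{equation}\label{majorant}
 \|x\|_z^2 \ = \ 2\Tr Q(x)+2\,|s_x(z)|^2\,.
\end{equation}
By homogeneity, $\kappa(x)$ and each of its covariant derivatives is
\begin{equation}\label{basicbound}
 O\big((1+\|x\|_z)^C\,e^{-2\pi|s_x(z)|^2}\big)
\end{equation}
for some $C$, uniformly in $x$ and $z$. The same holds if a factor $\kappa_j$ is
replaced by $\nu_j$ or by $e^{-2\pi|s_{x,j}|^2}$. Also
$\|x\|_z\ge e^{-C\operatorname{dist}(z,z_0)}\|x\|_{z_0}$. It follows that the series
(\ref{Thetadef}), and the similar series below, converge absolutely together with
their derivatives, locally uniformly in $\tau$, with majorants of moderate growth.
This justifies all our termwise differentiations and integrations.

\section{Estimates and identities for Fourier coefficients}\label{sec:estimates}

Throughout this section $U\subset\wt U$. The first lemma is the source of
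holomorphy.

\begin{lem}\label{lem:type}
For all $n$, $j$, and $\Phi$ we have $\partial\Theta_n(v,\Phi)/\partial v_j=d\eta$,
where $\eta$ is an $r$-form on $\wt X$ of moderate growth such that
$\int_X\eta\wedge\omega=0$ for every $\omega\in\cH(U)$.
\end{lem}

\begin{proof}
For $j>r$ take $\eta=0$. For $j\le r$, (\ref{transgression}) allows us to take
\[
 \eta \ = \ \pm\frac1{2v_j}\sum_{Q(x)=n}\Phi(g^{-1}x)\,
 (\kappa_1\wedge\dots\wedge\nu_j\wedge\dots\wedge\kappa_r)(\sqrt v\,x)\,.
\]
If $j\ge2$, then on $X$ the form $\eta$ has degree two in the factor $D_1$ and
$\omega$ has degree one in it, so $\eta\wedge\omega=0$.

For $j=1$ consider the following $(r-1)$-form of moderate growth on $X$:
\[
 \Xi \ = \ \sum_{Q(x)=n}\Phi(g^{-1}x)\,e^{-2\pi v_1|s_{x,1}|^2}\,
 (\kappa_2\wedge\dots\wedge\kappa_r)(\sqrt v\,x)\,.
\]
Let $\partial_1$ and $\bar\partial_1$ be the Dolbeault operators of $D_1$. The
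$\kappa_i$ are closed, so $d\Xi=(\partial_1+\bar\partial_1)\Xi$. By (\ref{dc}),
$\eta$ is a constant multiple of $(\partial_1-\bar\partial_1)\Xi$ on $X$. We may
assume that $\omega$ is the pullback of a holomorphic form by an element of $I$. It
is then divisible by $dz_1$ or by $d\bar z_1$, so one of $\partial_1\Xi\wedge\omega$
and $\bar\partial_1\Xi\wedge\omega$ vanishes. Thus $\eta\wedge\omega$ is a constant
multiple of $d(\Xi\wedge\omega)$, whose integral is zero.
\end{proof}

Next we let $v$ tend to infinity. Fix $n\in F$ and a $\wt U$-invariant function
$\Phi=\phi\otimes\phi'$, where $\phi\in S_\Q(V)^U$, $\phi'\in S_\Q(\Lambda)$, and
$\phi(0)=0$. Let $Y(n,\Phi)\subset\wt X$ be the image of the set of $(z,g)$ such that
$s_x(z)=0$ for some $x$ with $Q(x)=n$ and $\Phi(g^{-1}x)\ne0$. It is closed, and is
locally a finite union of submanifolds of codimension $r+1$. Because $\phi(0)=0$, only
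vectors $x=(y,\lambda)$ with $y\ne0$ occur when $g\in G(\Af)$. The preimage of
$Y(n,\Phi)$ in $X$ is therefore a finite union of compact immersed submanifolds,
again of codimension $r+1$. It contains the support of the cycle
\begin{equation}\label{Zsum}
 Z \ = \ \sum_{\lambda\in\Lambda}\phi'(\lambda)\,Z(n-Q(\lambda),\phi)\,,
\end{equation}
in which only finitely many terms are nonzero.

\begin{lem}\label{lem:limit}
Write $\Theta_n(t)=\Theta_n((t,\dots,t),\Phi)$. As $t\to\infty$:

1) $\Theta_n(t)$ and its derivatives tend to zero uniformly on compact subsets of
$\wt X\smallsetminus Y(n,\Phi)$.

2) If $b$ is a finite smooth rational $(r+1)$-chain in $\wt X$ whose boundary does not
meet $Y(n,\Phi)$, then $\int_b\Theta_n(t)$ tends to a rational number.

3) If $\beta$ is a rapidly decreasing $(r-1)$-form on $X$, then
$\int_X\Theta_n(t)\wedge\beta$ tends to $\int_Z\beta$.
\end{lem}

\begin{proof}
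Let $\Th=\Th_1\wedge\dots\wedge\Th_r$. If a section $s$ of $\xi$ is transverse to
zero, then $(\sqrt t\,s)^*\Th$ converges as a current to integration over the zero
set of $s$. This follows by rescaling the normal coordinates, since $\Th$ has fiber
integral one.

Fix a compact subset of $\wt D\times\wt G(\Af)/\wt U$. By (\ref{majorant}), only
finitely many of the $x$ in (\ref{Thetadef}) have $|s_x|<1$ somewhere on it. The
others satisfy $|s_x|^2\ge\varepsilon\|x\|_z^2$ for some $\varepsilon>0$ depending on
$n$, so by (\ref{basicbound}) their total contribution tends to zero with all
derivatives. If the compact set avoids $Y(n,\Phi)$, each of the finitely many
remaining terms also tends to zero. This proves 1).

For 2), deform $b$ slightly, keeping $\partial b$ fixed, so that the $r$-dimensional
faces of all its simplices avoid $Y(n,\Phi)$. This does not change the integral.
Lift one simplex to the symmetric space. Only finitely many $x$ matter, and for each
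of them $s_x$ has no zero on the boundary of the simplex. A homotopy of $s_x$ fixed
on the boundary makes it transverse to zero without changing the integral of
$(\sqrt t\,s_x)^*\Th$. That integral therefore tends to an integer. Since $\Phi$ is
rational-valued, 2) follows.

For 3) we need a bound which is uniform in the cusps. On $X$ the term indexed by
$x=(y,\lambda)$ is a multiple of $\kappa(\sqrt t\,y)$, where $y\ne0$ and
$Q(y)=m=n-Q(\lambda)$. We claim that for some $\varepsilon>0$ all the terms satisfy
\begin{equation}\label{epsbound}
 |s_y(z)|^2\ge\varepsilon\|y\|_z^2\,,\qquad\text{unless $m\gg0$ and $|s_y(z)|<1$.}
\end{equation}
If $\Tr m\le0$ this is immediate from (\ref{majorant}). If $\Tr m>0$, then $\lambda$
and $m$ lie in finite sets, and it is enough to bound $|s_y|$ from below. If $m$ has a
negative conjugate $m_j$, then $|s_y|^2\ge-2m_j$. Otherwise $m\gg0$, and
$|s_y|\ge1$ by assumption. This proves the claim.

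For $m\gg0$ split each term in two, using a smooth cutoff function of $|s_y|$ which
equals $1$ on $[0,1]$ and vanishes beyond $2$. The pieces with $|s_y|\le2$ form
finitely many $G(F)$-orbits, and each has compact support modulo its stabilizer. By
the first paragraph their contribution tends to $\int_Z\beta$. By (\ref{epsbound}),
every other piece, and every term with $m\not\gg0$, is
$O(e^{-\varepsilon t\|y\|_z^2})$. For a given $y$ the number of $\lambda$ is at most
polynomial in $\|y\|_z$, since $2\Tr Q(\lambda)\le2\Tr n+\|y\|_z^2$. The sum of these
remaining pieces thus tends to zero pointwise, and for $t\ge1$ it is dominated by a
fixed function of moderate growth. Dominated convergence completes the proof.
\end{proof}

The last lemma will let us discard rational numbers from Fourier coefficients.

\begin{lem}\label{lem:galois}
Let $\Psi:S(W)^{\wt U}\to M_4$ be an equivariant linear map, and let $\ell:\C\to\Q$
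be $\Q$-linear. For rational-valued $\Phi$ define $\Psi_\ell(\Phi)$ by applying $\ell$
to each Fourier coefficient of $\Psi(\Phi)$, and extend $\Psi_\ell$ by
$\C$-linearity. Then $\Psi_\ell$ is an equivariant map to $M_4$.
\end{lem}

\begin{proof}
Let $\sigma\in\operatorname{Aut}(\C)$ act on roots of unity by $a\in\widehat\Z^\times$.
For $h\in SL(2,\Af)$ put
$h_a=\left(\begin{smallmatrix}a&0\\0&1\end{smallmatrix}\right)h
\left(\begin{smallmatrix}a&0\\0&1\end{smallmatrix}\right)^{-1}$. By Shimura
\cite[\S1]{Shimura}, $M_4$ is spanned by forms with rational Fourier coefficients, and
the action of $\sigma$ on coefficients satisfies $\sigma\circ h=h_a\circ\sigma$. The
same relation holds on $S(W)$, with $\sigma$ acting on values. It suffices to check
this for upper and lower unipotent matrices, which generate the group. These act by
multiplication by $\psi(bQ)$ and by the Fourier conjugate of multiplication by
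$\psi(-cQ)$, where $b$ and $c$ are the off-diagonal entries. Replacing $\psi$ by
$\sigma\circ\psi=\psi(a\,\cdot)$ changes $b$ to $ab$ and $c$ to $c/a$, as required.
Hence $\sigma\Psi\sigma^{-1}$ is an equivariant linear map to $M_4$.

Take finitely many rational-valued functions $\Phi_i$. The coefficients of the forms
$\Psi(\Phi_i)$ span a finite-dimensional $\Q$-subspace of $\C$. The fixed field of
$\operatorname{Aut}(\C)$ is $\Q$, so on this subspace $\ell$ is a finite linear
combination $\sum c_\sigma\sigma$. Thus $\Psi_\ell$ agrees with
$\sum c_\sigma\,\sigma\Psi\sigma^{-1}$ on the span of the $\Phi_i$. Any pair $\Phi$,
$h\Phi$ lies in such a span, and the lemma follows.
\end{proof}

\section{Proof of Theorem~\ref{thm:modular}}\label{sec:proof1}

Fix $U$, an operator $u$ as in (\ref{udef}), and $\omega\in\cH_\Q(U)$. We set
$P(m,\phi,\omega)=0$ if $m$ is not totally positive. The main step is to construct
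modular forms with finitely many prescribed coefficients.

\begin{prop}\label{prop:main}
Let finitely many pairs $(n_i,\Phi_i)$ be given, with $n_i\in F$ and
$\Phi_i=\phi_i\otimes\phi_i'$, where $\phi_i\in uS_\Q(V)^U$ and
$\phi_i'\in S_\Q(\Lambda)$. Then there are a compact open subgroup $\wt U$ fixing the
$\Phi_i$ and an equivariant linear map $\Psi:S(W)^{\wt U}\to M_4$ such that, for each
$i$, the coefficient of $q^{n_i}$ in $\Psi(\Phi_i)$ is real and congruent modulo $\Q$ to
\[
 \sum_{\lambda\in\Lambda}\phi_i'(\lambda)\,P(n_i-Q(\lambda),\phi_i,\omega)\,.
\]
\end{prop}

\begin{proof}
Let $\wt U$ be the common stabilizer of the $\Phi_i$ in the principal congruence
subgroup of level $3$ of $L\oplus\mathcal O_F^5$. It contains $U$. By (\ref{uprops}),
Lemma~\ref{lem:limit} applies to each pair. Let $Y$ be the union of the sets
$Y(n_i,\Phi_i)$, and let $O\subset X$ be the complement of its preimage.

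Write $\omega=\omega_c+d\beta$ as in (H2), and let $\gamma$ be a rational $r$-cycle
Poincar\'e dual to $\omega_c$. Since $X\smallsetminus O$ has codimension $r+1$, we may
move $\gamma$ into $O$. After changing $\beta$ by a compactly supported form, we may
take $\omega_c$ to have compact support in $O$ and to be dual to $\gamma$ in $O$. Thus
$\int_\gamma\eta=\int_O\eta\wedge\omega_c$ for all closed $r$-forms $\eta$ on $O$. By
de Rham's theorem there is a real current $R$ with compact support in $O$ such that
\begin{equation}\label{Rdef}
 R(d\eta) \ = \ \int_X\eta\wedge\omega_c-\int_\gamma\eta
\end{equation}
for all $r$-forms $\eta$.

We claim that $\gamma$ bounds in $\wt X$. By (\ref{vanishing}) it suffices to show that
$\int_\gamma\eta=0$ for each locally invariant $r$-form $\eta$ on $\wt X$. The pullback
of $\eta$ to $X$ is closed, bounded, and locally invariant. On each component it is a
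combination of products of the area forms of the $D_j$, so it has even degree in each
factor. Since $\omega$ has degree one in each factor, the top-degree form
$\eta\wedge\omega$ vanishes. Hence
\[
 \int_\gamma\eta \ = \ \int_X\eta\wedge\omega_c \ = \ \int_X\eta\wedge\omega \ = \ 0\,.
\]
Choose a finite smooth rational chain $b$ in $\wt X$ whose boundary is the image of
$\gamma$.

For an $(r+1)$-form $\alpha$ on $\wt X$ which has moderate growth on $X$, put
\[
 \cC(\alpha) \ = \ \int_X\alpha\wedge\beta
 \ + \ (-1)^{r+1}\Big(R(\alpha)+\int_b\alpha\Big)\,.
\]
Let $\eta$ be an $r$-form on $\wt X$ of moderate growth on $X$. Stokes' formula gives
$\int_Xd\eta\wedge\beta=(-1)^{r+1}\int_X\eta\wedge(\omega-\omega_c)$ and
$\int_bd\eta=\int_\gamma\eta$. Together with (\ref{Rdef}) this yields
\begin{equation}\label{boundary}
 \cC(d\eta) \ = \ (-1)^{r+1}\int_X\eta\wedge\omega\,.
\end{equation}

Now define, for every $\Phi\in S(W)^{\wt U}$,
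\[
 \Psi(\Phi) \ = \ \vol(U)\,\cC\big(\Theta(\tau,\Phi)\big)
 \ = \ \vol(U)\sum_{n\in F}\cC\big(\Theta_n(v,\Phi)\big)\,q^n\,.
\]
This is modular of weight $4$, and $\Psi$ is equivariant. By Lemma~\ref{lem:type} and
(\ref{boundary}), each $\cC(\Theta_n(v,\Phi))$ is independent of $v$. So $\Psi(\Phi)$
is holomorphic and lies in $M_4$.

Since the coefficients do not depend on $v$, we may compute the one indexed by
$(n_i,\Phi_i)$ by taking $v=(t,\dots,t)$ and letting $t\to\infty$. By
Lemma~\ref{lem:limit}, the term involving $R$ tends to zero, the integral over $b$ tends
to a rational number, and the integral over $X$ tends to $\int_Z\beta$, where $Z$ is the
cycle (\ref{Zsum}). By (\ref{uprops}) we have $Z(m,\phi_i)=\partial\Delta_m$ for
rational chains $\Delta_m$, which we take to be zero unless $m\gg0$. Put
$\Delta=\sum_\lambda\phi_i'(\lambda)\Delta_{n_i-Q(\lambda)}$. Then
\[
 \int_Z\beta \ = \ \int_\Delta\omega-\int_\Delta\omega_c\,.
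\]
Because $\partial\Delta$ does not meet $O$, the last integral is, up to sign, the
intersection number of $\Delta$ and $\gamma$ in $O$. It is therefore rational. Finally
$\vol(U)\int_{\Delta_m}\omega\equiv P(m,\phi_i,\omega)$, which gives the stated
congruence.
\end{proof}

For a $\Q$-linear map $\ell:\R/\Q\to\Q$ and $\phi\in S_\Q(V)$, consider the formal series
\begin{equation}\label{fdef}
 f_\ell(\phi,\omega) \ = \ \sum_{m\gg0}\ell\big(P(m,\phi,\omega)\big)\,q^m\,.
\end{equation}
Its exponents lie in a lattice in $F$, since $\phi$ has compact support. We extend
$f_\ell$ to $S(V)\times\cH$ by $\C$-bilinearity.

\begin{prop}\label{prop:equiv}
The series $f_\ell(\phi,\omega)$ is a cusp form in $M_{3/2}$, and the map
$\phi\mapsto f_\ell(\phi,\omega)$ is equivariant.
\end{prop}

\begin{proof}
We may suppose that $\omega\in\cH_\Q(U)$ and $\phi\in S(V)^U$. We have
$f_\ell(\phi,\omega)=f_\ell(u\phi,u^{-1}\omega)$, and $u$ commutes with $\Mp$. It is
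therefore enough to treat $\phi$ in the subrepresentation $S_0=uS(V)^U$. Define a linear
map $A$ from $S_0\otimes S(\Lambda)$ to formal series by
\[
 A(\phi\otimes\phi') \ = \ f_\ell(\phi,\omega)\,\theta(\phi')\,.
\]

We first show that $A$ is an equivariant map to $M_4$. Given $\Phi$ in its domain and
$h\in SL(2,\Af)$, write $\Phi$ and $h\Phi$ as linear combinations of finitely many
rational pure tensors $\Phi_i$. For a finite set $N\subset F$, apply
Proposition~\ref{prop:main} to all pairs $(n,\Phi_i)$ with $n\in N$. Then apply
Lemma~\ref{lem:galois} to the map $w\mapsto\ell(\operatorname{Re}w)$. We obtain an
equivariant map $\Psi_N$ to $M_4$ which agrees with $A$ on $\Phi$ and on $h\Phi$ in all
the coefficients indexed by $N$. The forms $\Psi_N(\Phi)$ are fixed by the stabilizer of
$\Phi$, so they lie in a finite-dimensional space independent of $N$. A form in that
space is determined by finitely many coefficients. Hence $\Psi_N(\Phi)$ is independent
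of $N$ once $N$ is large, and it then equals $A(\Phi)$. The same holds for $h\Phi$. Thus
$A(\Phi)\in M_4$ and $A(h\Phi)=hA(\Phi)$.

It remains to divide by $\theta$. Comparing Fourier expansions gives
\[
 A(\phi\otimes\phi')\,\theta(\phi'') \ = \ A(\phi\otimes\phi'')\,\theta(\phi')\,,
\]
so the meromorphic function $H(\phi)=A(\phi\otimes\phi')/\theta(\phi')$ does not depend
on the choice of $\phi'$ with $\theta(\phi')\ne0$. Take for $\phi'$ the characteristic
function of the closure of $k\mathcal O_F^5$. Then $\theta(\phi')(\tau)\to1$ as the
integer $k$ tends to infinity, for each $\tau$. Thus $H(\phi)$ has no poles, and it lies
in $M_{3/2}$. Its Fourier expansion is $f_\ell(\phi,\omega)$, because these
$\theta(\phi')$ have constant term $1$ and can be cancelled in the ring of formal series.
The map $H$ is equivariant since $A$ and $\theta$ are. Finally, all the translates
$hH(\phi)=H(h\phi)$ have constant term zero by (\ref{fdef}), so $H(\phi)$ is a cusp form.
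\end{proof}

To prove the theorem, fix rational $\phi$ and $\omega$. As $\ell$ varies, the cusp forms
$f_\ell(\phi,\omega)$ have rational coefficients and are fixed by the stabilizer of
$\phi$. They therefore span a finite-dimensional $\Q$-vector space. Choose a basis
$g_i=\sum c_i(m)q^m$ of it, and exponents $m_j$, such that $c_i(m_j)=\delta_{ij}$. Then
\[
 \ell\big(P(m,\phi,\omega)\big) \ = \ \sum_i c_i(m)\,\ell\big(P(m_i,\phi,\omega)\big)
\]
for all $\ell$ and $m$. The maps $\ell$ separate the points of $\R/\Q$, so
$P(m,\phi,\omega)=\sum_ic_i(m)P(m_i,\phi,\omega)$. If $a_i\in\R$ lifts
$P(m_i,\phi,\omega)$, then $\sum a_ig_i$ is the required cusp form.
\hfill$\square$

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof2}

We use three results of Waldspurger \cite{W1,W2}; for the first see also \cite{GS}.
\begin{enumerate}
\item[(W1)] Let $\mathfrak p$ be a finite place and $\pi_{\mathfrak p}$ an irreducible
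representation of $SO(V_{\mathfrak p})$. The $SO(V_{\mathfrak p})$-coinvariants of
$S(V_{\mathfrak p})\otimes\pi_{\mathfrak p}$ have a unique irreducible quotient
$\wt\pi_{\mathfrak p}$, and it occurs as a quotient with multiplicity one.
\item[(W2)] The genuine cuspidal spectrum of $Mp(2)$ over $F$ has multiplicity one.
\item[(W3)] Let $\wt\pi$ be a genuine cuspidal representation of $Mp(2)$ which is
orthogonal to the unary theta series and has a nonzero $m$-th Fourier coefficient. Let
$V'$ be the sum of a hyperbolic plane and a line representing $m$. Then the theta lift
$\pi'$ of $\wt\pi$ to $SO(V')=PGL(2)$ is nonzero and cuspidal, and
$L(\frac12,\pi')\ne0$.
\end{enumerate}

By (\ref{Pinv}) we may replace $\omega$ by its average over $I$. By (H3) the
$I$-invariant $\pi$-isotypic forms make up a single copy of $\pi_f$. This copy is
spanned by its elements in $\cH_\Q$, because the Hecke eigenvalues of $\pi$ are rational.
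Proposition~\ref{prop:equiv} and (\ref{Pinv}) show that each $\ell$ gives a linear map
\begin{equation}\label{homspace}
 f_\ell: \ S(V)\otimes\pi_f \ \longrightarrow \ \{\text{cusp forms in }M_{3/2}\}
\end{equation}
which is $G(\Af)$-invariant and $\Mp$-equivariant.

The target is admissible and unitary, hence semisimple. It is multiplicity-free by (W2),
since a holomorphic form of weight $3/2$ is a lowest weight vector in a fixed
representation at each real place. By (W1), the only irreducible representation to which
the source has a nonzero invariant and equivariant map is
$\wt\pi_f=\bigotimes'\wt\pi_{\mathfrak p}$, and that map is unique up to a scalar.
Therefore all the maps $f_\ell$ in (\ref{homspace}) are proportional, and a nonzero one
has image $\wt\pi_f$.

If all the $P(m,\phi,\omega)$ vanish, take $P_\pi=0$ and $c_{\phi,\omega}=0$. Otherwise let
$P_\pi=P(m_0,\phi_0,\omega_0)$ be a nonzero value, and choose $\ell_0$ with
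$\ell_0(P_\pi)=1$. Write
$f_{\ell_0}(\phi,\omega)=\sum c_{\phi,\omega}(m)q^m$. Comparing the coefficients indexed by
$(m_0,\phi_0,\omega_0)$ shows that $f_\ell=\ell(P_\pi)f_{\ell_0}$ for every $\ell$. In other
words
\[
 \ell\big(P(m,\phi,\omega)-c_{\phi,\omega}(m)P_\pi\big) \ = \ 0
\]
for every $\ell$, which proves the theorem.\hfill$\square$

\begin{proof}[Proof of Corollary~\ref{cor:rank}]
Part 1) follows from Theorem~\ref{thm:main} and Remark~\ref{rem:darmon}. For part 2),
suppose that $P(m,\phi,\omega)\ne0$. Then $m=Q(x)$ for some $x\in V$, and
$c_{\phi,\omega}(m)\ne0$. So the cuspidal representation $\wt\pi$ with finite part
$\wt\pi_f$ found above has a nonzero $m$-th Fourier coefficient. Almost all
$\pi_{\mathfrak p}$ are infinite-dimensional, so $\wt\pi$ is orthogonal to the unary theta
series, and (W3) applies.

At almost every place $\wt\pi_{\mathfrak p}$ is the theta lift both of $\pi_{\mathfrak p}$
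from $V$ and of $\pi'_{\mathfrak p}$ from $V'$. The unramified correspondence then shows
that $\pi'_{\mathfrak p}$ is the twist of $\pi_{\mathfrak p}$ by the quadratic character
attached to the ratio of the discriminants of $V$ and $V'$. This ratio is the discriminant
of the plane $x^\perp$, whose character is the character $\chi_m$ of $K_m/F$. By strong
multiplicity one, $\pi'$ is the twist by $\chi_m$ of the representation of $PGL(2)$ attached
to $E$. Its central $L$-value is nonzero by (W3).
\end{proof}

\section{Other characters and quaternion algebras}\label{sec:questions}

If $\chi$ is a quadratic Hecke character of $F$, then Theorem~\ref{thm:main} applies to
$\pi\otimes(\chi\circ\operatorname{Nrd})$. It therefore also covers sums of Darmon points
weighted by the genus characters $\chi\circ N_{K_m/F}$, with $\chi$ fixed and $m$ varying.
If the Hecke eigenvalues of $\pi$ generate a field of degree $e$, we may apply the argument
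of Section~\ref{sec:proof2} to the sum of its $e$ conjugates. The maps $f_\ell$ then lie in a
space of dimension at most $e$, and so the numbers $P(m,\phi,\omega)$ span a $\Q$-vector space
of dimension at most $e$.

The following questions are not answered by our method.
\begin{enumerate}
\item Is $P_\pi\ne0$ exactly when $L(s,\pi)$ has a simple zero at its center? This is what the
Gross--Zagier formula conjectured in \cite{Gartner} suggests.
\item Do different quaternion algebras give the same line in $E(\C)\otimes\Q$? If one could
compare an algebra with $r\ge2$ to one defining a Shimura curve, the algebraicity of the traces
would follow from that of Heegner points.
\item Is there an analog for the Darmon points of \cite{GMS} over fields with complex places?
Our argument needs the totally positive definite space $\Lambda$, which does not exist over
such a field.
\end{enumerate}

\begin{thebibliography}{99}

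\bibitem{BS} U.~Bader and R.~Sauer, {\em Higher Kazhdan property and unitary cohomology of
arithmetic groups}, arXiv:2308.06517.

\bibitem{BD} M.~Bertolini and H.~Darmon, {\em The rationality of Stark--Heegner points over
genus fields of real quadratic fields}, Ann. of Math. {\bf 170} (2009), 343--370.

\bibitem{Borcherds} R.~Borcherds, {\em The Gross--Kohnen--Zagier theorem in higher dimensions},
Duke Math. J. {\bf 97} (1999), 219--233; correction, {\bf 105} (2000), 183--184.

\bibitem{Borel} A.~Borel, {\em Stable real cohomology of arithmetic groups II}, in Manifolds and
Lie groups, Progr. Math. {\bf 14}, Birkh\"auser, 1981, 21--55.

\bibitem{Branchereau} R.~Branchereau, {\em The Kudla--Millson form via the Mathai--Quillen
formalism}, arXiv:2211.10341.

\bibitem{Chr1} M.~B.~Christensen, {\em Linking numbers and non-holomorphic Siegel modular forms},
arXiv:2410.17231.

\bibitem{Chr2} M.~B.~Christensen, {\em Linking numbers and special differential characters in
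arithmetic hyperbolic manifolds}, arXiv:2610.18503.

\bibitem{Darmon} H.~Darmon, {\em Rational points on modular elliptic curves}, CBMS Regional
Conference Series in Mathematics {\bf 101}, 2004.

\bibitem{DL} H.~Darmon and A.~Logan, {\em Periods of Hilbert modular forms and rational points on
elliptic curves}, Int. Math. Res. Not. (2003), no.~40, 2153--2180.

\bibitem{DT} H.~Darmon and G.~Tornar\'\i a, {\em Stark--Heegner points and the Shimura
correspondence}, Compositio Math. {\bf 144} (2008), 1155--1175.

\bibitem{DV} H.~Darmon and J.~Vonk, {\em Real quadratic Borcherds products}, Pure Appl. Math. Q.
{\bf 18} (2022).

\bibitem{FM} J.~Funke and J.~Millson, {\em The geometric theta correspondence for Hilbert modular
surfaces}, Duke Math. J. {\bf 163} (2014), 65--116.

\bibitem{GS} W.~T.~Gan and G.~Savin, {\em Representations of metaplectic groups I: epsilon
dichotomy and local Langlands correspondence}, Compositio Math. {\bf 148} (2012), 1655--1694.

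\bibitem{Gartner} J.~G\"artner, {\em Darmon's points and quaternionic Shimura varieties}, Canad. J.
Math. {\bf 64} (2012), 1248--1288.

\bibitem{Gotzky} F.~G\"otzky, {\em \"Uber eine zahlentheoretische Anwendung von Modulfunktionen
zweier Ver\"anderlicher}, Math. Ann. {\bf 100} (1928), 411--437.

\bibitem{GKZ} B.~Gross, W.~Kohnen, and D.~Zagier, {\em Heegner points and derivatives of
$L$-series II}, Math. Ann. {\bf 278} (1987), 497--562.

\bibitem{GM} X.~Guitart and M.~Masdeu, {\em Computation of ATR Darmon points on non-geometrically
modular elliptic curves}, arXiv:1204.6680.

\bibitem{GMS} X.~Guitart, M.~Masdeu, and M.~H.~\c{S}eng\"un, {\em Darmon points on elliptic curves
over number fields of arbitrary signature}, arXiv:1404.6650.

\bibitem{Harder} G.~Harder, {\em Eisenstein cohomology of arithmetic groups. The case $GL_2$},
Invent. Math. {\bf 89} (1987), 37--118.

\bibitem{Kudla} S.~Kudla, {\em Algebraic cycles on Shimura varieties of orthogonal type}, Duke
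Math. J. {\bf 86} (1997), 39--78.

\bibitem{Kudla2} S.~Kudla, {\em Remarks on generating series for special cycles on orthogonal
Shimura varieties}, Algebra Number Theory {\bf 15} (2021).

\bibitem{KM1} S.~Kudla and J.~Millson, {\em The theta correspondence and harmonic forms I}, Math.
Ann. {\bf 274} (1986), 353--378.

\bibitem{KM2} S.~Kudla and J.~Millson, {\em Intersection numbers of cycles on locally symmetric
spaces and Fourier coefficients of holomorphic modular forms in several complex variables}, Publ.
Math. IH\'ES {\bf 71} (1990), 121--172.

\bibitem{LS} J.-S.~Li and B.~Sun, {\em Low degree cohomologies of congruence groups}, Sci. China
Math. {\bf 62} (2019).

\bibitem{MQ} V.~Mathai and D.~Quillen, {\em Superconnections, Thom classes, and equivariant
differential forms}, Topology {\bf 25} (1986), 85--110.

\bibitem{MS} Y.~Matsushima and G.~Shimura, {\em On the cohomology groups attached to certain vector
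valued differential forms on the product of the upper half planes}, Ann. of Math. {\bf 78} (1963),
417--449.

\bibitem{Oda} T.~Oda, {\em Periods of Hilbert modular surfaces}, Progr. Math. {\bf 19},
Birkh\"auser, 1982.

\bibitem{Shimura} G.~Shimura, {\em The special values of the zeta functions associated with Hilbert
modular forms}, Duke Math. J. {\bf 45} (1978), 637--679.

\bibitem{W1} J.-L.~Waldspurger, {\em Correspondance de Shimura}, J. Math. Pures Appl. {\bf 59}
(1980), 1--132.

\bibitem{W2} J.-L.~Waldspurger, {\em Correspondances de Shimura et quaternions}, Forum Math.
{\bf 3} (1991), 219--307.

\bibitem{Yoshida} H.~Yoshida, {\em On the zeta functions of Shimura varieties and periods of Hilbert
modular forms}, Duke Math. J. {\bf 75} (1994), 121--191.

\bibitem{YZZ} X.~Yuan, S.-W.~Zhang, and W.~Zhang, {\em The Gross--Kohnen--Zagier theorem over totally
real fields}, Compositio Math. {\bf 145} (2009), 1147--1162.

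\end{thebibliography}

\end{document}
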